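\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\J}{\mathbb J}
\newcommand{\M}{\mathbb M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cP}{\mathcal P}
\newcommand{\sa}{\mathsf a}
\newcommand{\se}{\mathsf e}
\newcommand{\sm}{\mathsf m}
\newcommand{\ff}{\mathsf f}
\newcommand{\ep}{\epsilon}
\newcommand{\vp}{\varphi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Interacting particle systems with oscillating long range interactions: derivation of the Balescu--Lenard equation from Newton's equations}
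\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We derive the nonlinear, spatially homogeneous Balescu--Lenard equation, including its dielectric function, from Newton's equations for identical particles in three dimensions. The dynamics contains no noise, and the Poissonian initial state may be far from equilibrium. The convergence holds on the kinetic timescale for as long as the solution remains regular and Penrose stable. The scaling limit is not the usual mean-field one: the pair potential is an oscillating Coulomb potential cut off at a large distance, the plasma parameter diverges logarithmically, and the gas expands at an asymptotically negligible rate. The Balescu--Lenard operator of every radial, positive definite Schwartz potential arises in this way. The main step is a proof that each particle moves in a Gaussian force field with friction.
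\end{abstract}

\tableofcontents

\section{Introduction}

The goal of this paper is to obtain the Balescu--Lenard equation \cite{Ba,Le} as a scaling limit of
\begin{equation}\label{newton0}
\ddot X_j=-\sum_l\nabla\Phi(X_j-X_l),
\end{equation}
with randomness only in the initial data. This kinetic equation describes a homogeneous gas in which each particle interacts weakly with many others. It differs from the Landau equation by a dielectric function, which accounts for screening by the rest of the gas and depends on the unknown.

Nota, Vel\'azquez and Winter \cite{NVW1,NVW2} proposed to replace \eqref{newton0} by the motion of one particle in a Gaussian force field with friction. They computed the coefficients for a given medium and closed the equation by identifying the medium with the law of the particle. Both the replacement and the closure are formal in their work.

For the full interacting system, the consistency results \cite{BPS,Du,DS} stop before the kinetic timescale. That timescale has been reached for a particle in a given random field \cite{KP} and for truncated hierarchies \cite{VW,DL}, with an added diffusion in \cite{DL}. Bodineau and Le Bris \cite{BL} reached it for a particle in a free gas in dimension at least four. Screening is absent from all of these limits. The Balescu--Lenard equation itself is studied in \cite{DW,JN}. To our knowledge it has not been derived from a deterministic particle system in any scaling.

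We give such a derivation (Theorem \ref{main}). The screening is of order one, the velocity distribution changes by order one, and there is no smallness assumption on the data or on the kinetic time. The scaling has three special features.
\begin{itemize}
\item The Fourier transform of $\Phi$ lies in a shell of width $1/R\ll1$ around the unit sphere.
\item The plasma parameter, which is the number of particles per interacting Fourier mode, diverges as a small power of $\log R$.
\item The gas expands slowly. The bulk velocity and the total dilation can both tend to zero, and they leave no trace in the limit equation.
\end{itemize}
The proof uses all three. In particular, it does not settle the conjecture for a fixed potential in the usual mean-field scaling, which is the scaling considered in \cite{NVW2}.

We follow the effect of adding one particle over the whole kinetic time. The response of the gas is a large random operator, but the geometry of the shell forces its local part to be deterministic. This yields the friction term and a Gaussian integration by parts formula for the field. The expansion carries each Fourier mode across the shell in a bounded time, so both have finite memory. We obtain a kinetic equation with broadened resonances, and finally remove the broadening.

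Several ideas come from elsewhere. Adding a particle is the dynamical cavity method \cite{MPV,AMZ}; discrete derivatives in the initial data were used for mean-field dynamics in \cite{Du}, and Stein's method on Poisson space is developed in \cite{PSTU}. That thin spectra or random couplings can make a closure exact goes back to \cite{Br,Kr}. Dressed particles are due to Rostoker \cite{Ro}, and a formal derivation by Gaussian integration by parts is given in \cite{FB}. The expanding states are homoenergetic flows \cite{JNV}. Section \ref{ss:energy} uses a modulated energy, in the spirit of \cite{Se}.

Section \ref{s:frame} defines the system and Section \ref{s:results} states the results. The approximation by a tagged particle is established in Section \ref{s:tag}, and the theorems are proved in Section \ref{s:proofs}. The Appendix contains the estimates for the shell.

\section{Mathematical framework}\label{s:frame}

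\subsection{The particle system}

Fix a number $\tau\ge1$, a profile $0\le a\in C_c^\infty(\R)$, and a probability measure $f_0$ on $\R^3$ with
\begin{equation}\label{gauss}
\int e^{c|v|^2}f_0(dv)<\infty\quad\text{for some }c>0 .
\end{equation}
The large parameter is the range $R$ of the interaction. For a small fixed $\beta>0$ we take
\begin{equation}\label{scaling}
\mu=(\log R)^\beta,\qquad n=\frac{\mu}{(2\pi)^3R},\qquad R\le L\le\mu R,\qquad N=nL^3,\qquad H=\frac1{\tau R}.
\end{equation}
Here $n$ is the density, $L$ the side of the box and $H$ the expansion rate. The pair potential is the radial Schwartz function
\begin{equation}\label{pot}
\Phi(x)=\frac1{(2\pi)^3n}\int a\big(R(|k|-1)\big)e^{ik\cdot x}dk
=\frac{4\pi}{\mu|x|}\int a(\lambda)\Big(1+\frac\lambda R\Big)\sin\Big(|x|+\frac{\lambda|x|}R\Big)d\lambda .
\end{equation}
Let $\omega=\{(x_j,v_j)\}$ be a Poisson process on $[0,L)^3\times\R^3$ with intensity $n\,dx\,f_0(dv)$. We solve
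\begin{equation}\label{newton}
\ddot X_j=-\sum_l\sum_{m\in\mathbb Z^3}\nabla\Phi\big(X_j-X_l-(1+Ht)Lm\big),\qquad X_j(0)=x_j,\quad\dot X_j(0)=v_j+Hx_j .
\end{equation}
The points $X_j+(1+Ht)Lm$ then form an exact solution of the autonomous system \eqref{newton0} in $\R^3$. We observe the velocities relative to the bulk flow,
\[
W_j(t)=\dot X_j(t)-\frac H{1+Ht}X_j(t).
\]

\subsection{Computation of the kinetic timescale}

Put $y_j=X_j/(1+Ht)$ and $t'=t/(1+Ht)$. Then $dy_j/dt'=(1+Ht)W_j$ and $d^2y_j/dt'^2=(1+Ht)^3\ddot X_j$. We apply Poisson summation and drop the prime. On the fixed torus $\mathbb T=\R^3/L\mathbb Z^3$, \eqref{newton} becomes
\begin{equation}\label{comoving}
\ddot y_j=-\nabla\vp(t,y_j),\qquad \vp(t,y)=\frac1N\sum_{k\in\frac{2\pi}L\mathbb Z^3}a_k(t)\sum_le^{ik\cdot(y-y_l(t))},
\end{equation}
where
\[
a_k(t)=(1-Ht)\,a(\lambda_k(t)),\qquad\lambda_k(t)=R(|k|-1)-|k|t/\tau .
\]
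Consider times $t\le C\mu$ and large $R$. The smallest interval $I_k$ containing the support of $a_k$ satisfies
\begin{equation}\label{active}
|I_k|\le\tau_0:=\tau(1+\operatorname{diam}\operatorname{supp}a),\qquad \#\{k:t\in I_k\}\le CN/\mu .
\end{equation}
For independent positions the force therefore has variance of order $1/\mu$, and the kinetic timescale is $\mu$. On this scale $Ht\to0$ and $t-t'\to0$.

\section{Kinetic limits}\label{s:results}

\subsection{The kinetic equations}

Write $\hat f(\xi)=\int e^{-i\xi\cdot v}f(dv)$, and $\varrho_\theta(r)=-r\hat f(r\theta)$ for $r\ge0$, $\theta\in S^2$. The dielectric function is
\[
\Delta_f(\sigma,\theta,z)=1-\sigma\int_0^\infty e^{irz}\varrho_\theta(r)\,dr=1+\sigma\int\frac{\theta\cdot\nabla f(w)}{z+i0-\theta\cdot w}\,dw,\qquad\operatorname{Im}z\ge0 .
\]
The Balescu--Lenard equation with profile $a$ is
\begin{gather}
\partial_tf=\nabla\cdot\int B_f(v,w)\big(f(w)\nabla f(v)-f(v)\nabla f(w)\big)dw,\label{BL}\\
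B_f(v,w)=\pi\int_\R\int_{S^2}\theta\otimes\theta\,\frac{a(\lambda)^2\,\delta(\theta\cdot(v-w))}{|\Delta_f(a(\lambda),\theta,\theta\cdot v)|^2}\,d\theta\,d\lambda .\notag
\end{gather}
Let $U$ be a radial Schwartz potential with $\hat U\ge0$, and choose $a(\lambda)=\hat U((8|\lambda|)^{1/4})$. Polar coordinates give
\[
B_f(v,w)=\pi\int_{\R^3}k\otimes k\,\frac{\hat U(k)^2\,\delta(k\cdot(v-w))}{|\Delta_f(\hat U(k),k/|k|,k\cdot v/|k|)|^2}\,dk .
\]
Up to the unit of time, this is the usual Balescu--Lenard kernel of $U$.

For finite $\tau$ we need a broadened version. Let $p_{\lambda,\theta}$ be the measure on $[0,\infty)$ solving the Volterra equation
\begin{equation}\label{defp}
p_{\lambda,\theta}(dr)=a(\lambda)\delta_0(dr)+a(\lambda+r/\tau)\,(p_{\lambda,\theta}*\varrho_\theta)(r)\,dr .
\end{equation}
Define
\begin{align}
S_\theta(r)&=\int_\R d\lambda\iint p_{\lambda,\theta}(dr_1)\,\overline{p_{\lambda+r/\tau,\theta}}(dr_2)\,\hat f\big((r-r_1+r_2)\theta\big),\notag\\
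A^\tau[f](v)&=\int_{S^2}\theta\otimes\theta\int_0^\infty e^{ir\theta\cdot v}S_\theta(r)\,dr\,d\theta,\label{defA}\\
b^\tau[f](v)&=-i\int_{S^2}\theta\int_\R\int e^{ir\theta\cdot v}p_{\lambda,\theta}(dr)\,d\lambda\,d\theta .\notag
\end{align}
These coefficients are real, since $\theta\mapsto-\theta$ conjugates the integrands. With $\tilde p(u)=\int e^{iru}p(dr)$ we have
\[
S_\theta(r)=\iint e^{-ir\theta\cdot w}\,\tilde p_{\lambda,\theta}(\theta\cdot w)\,\overline{\tilde p_{\lambda+r/\tau,\theta}(\theta\cdot w)}\,d\lambda\,f(dw).
\]
Thus $S_\theta$ is positive definite on $\R$, and $A^\tau\ge0$. The broadened equation is
\begin{equation}\label{BLtau}
\partial_tf=\nabla\cdot\big(A^\tau[f]\nabla f-b^\tau[f]f\big).
\end{equation}
For $\tau=\infty$ and stable $f$ we get $\tilde p_{\lambda,\theta}=a(\lambda)/\Delta_f$. Hence $A^\infty=\int B_ff\,dw$ and $b^\infty=\int B_f\nabla f\,dw$, and \eqref{BLtau} is \eqref{BL}.

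\subsection{Main results}

Let $0\le a\in C_0(\R)\cap L^1(\R)$. A \emph{regular stable solution} of \eqref{BL} on $[0,T]$ is a solution $f\in C([0,T];L^2)\cap L^\infty(0,T;H^8)$ consisting of probability densities with bounded first moments, such that
\begin{equation}\label{penrose}
\Delta_{f(t)}(\sigma,\theta,z)\ne0\qquad\text{for }t\le T,\quad0\le\sigma\le\max a,\quad\theta\in S^2,\quad\operatorname{Im}z\ge0 .
\end{equation}
Choose profiles $a^\tau\in C_c^\infty$ with $0\le a^\tau\le\max a$ and $a^\tau\to a$ in $L^1\cap L^\infty$. If $a\in C_c^\infty$, one can take $a^\tau=a$. Below, $0<\beta<\beta_0$, where $\beta_0$ is an absolute constant.

\begin{theorem}\label{main}
Let $f$ be a regular stable solution of the Balescu--Lenard equation \eqref{BL} on $[0,T]$, with initial datum $f_0$ satisfying \eqref{gauss}. Consider Newton's equations \eqref{scaling}--\eqref{newton} with profile $a^\tau$. Then, for all $\phi\in C_b^\infty(\R^3)$ and $\delta>0$,
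\[
\lim_{\tau\to\infty}\limsup_{R\to\infty}\ \mathbb P\bigg(\sup_{t\le T}\Big|\frac1N\sum_j\phi\big(W_j(\mu t)\big)-\int\phi(v)f(t,v)\,dv\Big|>\delta\bigg)=0 .
\]
\end{theorem}

This is the combination of the next two theorems. The first needs neither regularity nor stability of $f_0$.

\begin{theorem}\label{fixedtau}
Fix $\tau\ge1$, $0\le a\in C_c^\infty$ and $f_0$ satisfying \eqref{gauss}. Equation \eqref{BLtau} has a unique global, weakly continuous solution $f^\tau$ in the probability measures with datum $f_0$. For all $T>0$ and $\phi\in C_b^\infty$,
\[
\sup_{t\le T}\Big|\frac1N\sum_j\phi\big(W_j(\mu t)\big)-\int\phi\,df^\tau(t)\Big|\longrightarrow0\quad\text{in probability as }R\to\infty .
\]
If a tagged particle with law $L^{-3}dx\,f_0(dv)$ is added to $\omega$, its velocity $W(\mu t)$ converges in finite-dimensional distributions to the diffusion with generator $\nabla\cdot A^\tau[f^\tau(t)]\nabla+b^\tau[f^\tau(t)]\cdot\nabla$.
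\end{theorem}

\begin{theorem}\label{pde}
Under the assumptions of Theorem \ref{main}, let $f^\tau$ solve \eqref{BLtau} with profile $a^\tau$ and datum $f_0$. Then $f^\tau\to f$ in $C([0,T];H^7\cap L^1)$ as $\tau\to\infty$.
\end{theorem}

\begin{remark}
A diagonal argument gives a single limit in which $\tau=\tau(R)\to\infty$ slowly. We may take $L=\sqrt\tau R$. The range is then much smaller than the box, and the bulk velocity is $O(\tau^{-1/2})$ throughout the box.
\end{remark}

\begin{remark}\label{exist}
Every density $f_0\in H^8$ satisfying \eqref{gauss} and \eqref{penrose} generates a regular stable solution for some $T>0$; see the end of Section \ref{ss:pde}. Anisotropic Gaussians are examples far from equilibrium. For global solutions near Maxwellians see \cite{DW}.
\end{remark}

\section{Approximation by a tagged particle in a Gaussian field}\label{s:tag}

Until the end of Section \ref{ss:energy} we fix $\tau,a,f_0,T$ as in Theorem \ref{fixedtau}. The parameter $R$ is large and times lie in $[0,\mu T]$. Constants $C,c>0$ may depend on the fixed data and on $\beta$, but exponents in $\mu^C$ are absolute. We write
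\[
K\ \text{ for any bound }\ C\exp\big(C(\log R)^{9/10}\big),\qquad\ep\ \text{ for any bound }\ CR^{-c}.
\]
Thus $K\ep$ and $\sqrt\ep$ are again of type $\ep$. We choose $\beta_0$ so that $\mu^C\le(\log R)^{1/10}$ for the finitely many absolute exponents that occur. The symbol $O_2(\ep)$ denotes a random quantity of mean square at most $\ep$, uniformly in its deterministic parameters. Set
\[
\Lambda=\mu\sqrt{\log R},\qquad d_0=\mu^3\Lambda .
\]
By \eqref{gauss}, conditioning $f_0$ on $\{|v|\le\Lambda\}$ changes the law of $\omega$ by $o(1)$ in total variation. We make this change from now on.

\subsection{Generalities about the fields}

Let $\cZ=\{k\in\frac{2\pi}L\mathbb Z^3:||k|-1|\le\mu^3/L\}$. It contains all modes that occur in \eqref{comoving}. We have $N\ge L^2$ and $|\cZ|\le\mu^CN$. Let $\cH$ be the space of real trigonometric polynomials with spectrum in $\cZ$, with scalar product $\la g,h\ra=n\int_{\mathbb T}gh$. Matrix elements refer to the orthonormal basis $N^{-1/2}e^{ik\cdot y}$ of its complexification. The functions $\se_y=N^{-1}\sum_{k\in\cZ}e^{ik\cdot(\,\cdot\,-y)}$ satisfy
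\[
\la\se_y,g\ra=g(y),\qquad\|\se_y\|\le\mu^C,\qquad n\int_{\mathbb T}\se_x\otimes\se_x\,dx=I .
\]
We write $\partial\se_y$ for the derivative in $y$. The field in \eqref{comoving} is $\sa(t)\sum_j\se_{y_j(t)}$, where $\sa(t)$ is the multiplier with symbol $a_k(t)$. The following lemma is proved in the Appendix.

\begin{lemma}\label{shell}
\begin{enumerate}
\item[(i)] For $0\neq m\in\mathbb Z^3$, at most $\mu^CN/|m|$ pairs $k,k'\in\cZ$ satisfy $k-k'=2\pi m/L$.
\item[(ii)] For $g\in\cH$ we have $n\int_{\mathbb T}g^4\le\ep\|g\|^4$.
\item[(iii)] For $1\le d\le L$ there is $\eta_d\ge0$ with $\int_{\mathbb T}\eta_d\le C$ such that
\[
\sup_{B(x,d)}g^2\le\mu^Cd^2\int_{\mathbb T}g(x+u)^2\eta_d(u)\,du\qquad(g\in\cH).
\]
\item[(iv)] With probability at least $1-R^{-100}$ we have $|\omega|\le2N$ and
\begin{equation}\label{sieve}
\sum_j\sup_{B(x_j,d)}g^2\le\mu^C(d^2+\log R)\|g\|^2\qquad\text{for all }g\in\cH,\ d\ge1 .
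\end{equation}
\end{enumerate}
\end{lemma}

Call the event in (iv) $\cG$. It is preserved by translations and by removing particles.

Let $z=(x,v)$ have law $L^{-3}dx\,f_0(dv)$, independently of $\omega$, and let $\E_z$ be the average over $z$ alone. We use the Mecke formula and the Poincar\'e inequality \cite[Theorems 4.1 and 18.7]{LP}:
\begin{equation}\label{poisson}
\E\sum_j\Psi((x_j,v_j),\omega)=N\,\E\,\Psi(z,\omega+z),\qquad\Var\Psi\le N\,\E|\Psi(\omega+z)-\Psi(\omega)|^2 .
\end{equation}
In particular $\mathbb P(\omega+z\notin\cG)\le CR^{-50}$. On this exceptional event the trivial bound $\|\vp\|\le\mu^C(|\omega|+1)$ makes all contributions below negligible, and we omit them.

If the law of a random $g\in\cH$, or of a random operator $O$ on $\cH$, is translation invariant, then $\E g=0$, $\E O$ is a multiplier, and
\begin{equation}\label{stat}
\E\,g(u)^2=N^{-1}\E\|g\|^2,\qquad\E\|O\se_u\|^2=N^{-1}\E\|O\|_\HS^2 .
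\end{equation}

We also need a local norm. Let $w=c(1+|u|^2)^{-4}$ with $\int_{\R^3}w=1$, and set
\[
m(g,y)^2=\int_{\R^3}w(u)\,g(y+u)^2du .
\]
Let $\cB$ be the Hilbert space of functions on $\R^3$ with spectrum in $\{|k|\le2\}$ and norm $\|g\|_\cB=m(g,0)$. There is a fixed even Schwartz function $\kappa$ with $g=\kappa*g$ on $\cB$. Hence
\[
|\nabla^jg(y)|\le C_j\,m(g,y)\le C_j\la y\ra^4\|g\|_\cB .
\]
Define $r_x:\cH\to\cB$ by $r_xg=g(x+\cdot)$. Then $\se_{x+Y}=r_x^*\mathsf k_Y$, where $\mathsf k_Y\in\cB$ represents evaluation at $Y$. For $|Y|\le d_0$, this vector and its derivatives in $Y$ are bounded by $K$. By Jensen's inequality and Lemma \ref{shell}(ii),
\begin{equation}\label{loc}
n\int\|r_xg\|_\cB^2\,dx=\|g\|^2,\qquad n\int\|r_xg\|_\cB^4\,dx\le\ep\|g\|^4 .
\end{equation}
Suppose $\omega\in\cG$ and $|y_j-x_j|\le d_0$. Summing \eqref{sieve} over dyadic $d$, and then using duality, we obtain
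\begin{equation}\label{sample}
\sum_jm(g,y_j)^2\le\mu^C\log R\,\|g\|^2,\qquad\Big\|\sum_jc_j\,\partial^\alpha\se_{y_j}\Big\|^2\le\mu^C\log R\sum_j|c_j|^2\quad(|\alpha|\le2).
\end{equation}
In particular $g\mapsto(r_{x_j}g)_j$ has norm at most $K$ from $\cH$ to $\ell^2(\cB)$.

\subsection{The truncated dynamics}

Let $\chi$ be a smooth cutoff, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
F(g,y)=-\chi\big(m(g,y)^2/\Lambda^2\big)\nabla g(y).
\]
Since $|\nabla^jw|\le C_jw$, we have for $j\ge0$ and $l\ge1$
\begin{equation}\label{F}
|\partial_y^jF|\le C_j\min(m(g,y),\Lambda),\qquad|\partial_y^j\partial_g^lF[h_1,\dots,h_l]|\le C_{j,l}\prod_im(h_i,y).
\end{equation}
Given a forcing $h(t)\in\cH$, consider
\begin{equation}\label{trunc}
\ddot y_j=F(\vp(t),y_j),\qquad\vp(t)=h(t)+\sa(t)\sum_j\se_{y_j(t)},\qquad(y_j,\dot y_j)(0)=(x_j,v_j).
\end{equation}
From now on $y_j,\vp$ denote the solution with $h=0$. The truncation is removed in Section \ref{ss:energy}.

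For any forcing, $|y_j-x_j|$ and $|\dot y_j|$ are at most $d_0$. On $\cG$, \eqref{sample} and \eqref{F} show that the vector of forces is Lipschitz in $(y_j)\in\ell^2$ and $h\in\cH$, with constant $\mu^C\log R$. The equation is of second order, so Gronwall's lemma costs a factor $\exp(\mu^C\sqrt{\log R})\le K$. The map $h\mapsto\vp$ is therefore $K$-Lipschitz in the norm $\sup_t\|\cdot\|$. Its derivative at any $h$ has the form
\[
\J h'(t)=h'(t)+\int_0^tJ(t,s)h'(s)\,ds,\qquad\|J(t,s)\|\le K .
\]
The symbols $\J,J$ will refer to $h=0$, and we put $J=0$ outside $\cG$.

For a measure $\nu$ on $[0,\mu T]$ let $|h|_\nu^2=\int\|h(t)\|_\cB^2\,\nu(dt)$. A map $G$ from $C([0,\mu T];\cB)$ to a Hilbert space is called \emph{regular} if, for some $\nu$ of mass at most $K$ and all $g,h$,
\[
\|G'(g)h\|\le K|h|_\nu,\qquad\|G(g+h)-G(g)-G'(g)h\|\le K|h|_\nu^2 .
\]
Products of regular maps bounded by $K$ are regular.

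Let $Y^0(v,g)$ solve $\ddot Y=F(g(t),Y)$ with data $(0,v)$. Differentiate this equation up to three times in $g$, and use \eqref{F} and Gronwall's lemma. This shows that $Y^0_t$ and $\dot Y^0_t$ are regular, with $\nu$ the Lebesgue measure on $[0,t]$. It also shows that the kernel $\partial Y^0_t/\partial g(s)$ of the derivative is bounded by $K$ and regular, with $\delta_s$ added to $\nu$.

System \eqref{trunc} can now be written
\[
\vp=h+\mathcal N(\vp),\qquad\mathcal N(\vp)(t)=\sa(t)\sum_jr_{x_j}^*\mathsf k_{Y^0_t(v_j,r_{x_j}\vp)} .
\]
Thus $\J=(I-\M)^{-1}$, where $\M=\mathcal N'(\vp)$ has the Volterra kernel
\begin{equation}\label{Mker}
M(t,s)=\sa(t)\sum_jr_{x_j}^*\,G_{t,s}(v_j,r_{x_j}\vp)\,r_{x_j}.
\end{equation}
Here $G_{t,s}$ is regular, bounded by $K$, and takes values in the operators of rank at most three on $\cB$.

\subsection{Adding one particle}

Let $y_z=x+Y_z$ be the path of the particle $z$ in the system $\omega+z$, and let $\vp+\psi_z$ be the field of that system. It is also the field of $\omega$ with the forcing $h_z(t)=\sa(t)\se_{y_z(t)}$. Hence $\sup_t\|\psi_z\|\le K$. Let $\tilde\J=I+\tilde J$ be the derivative of $h\mapsto\vp$ for the system $\omega$ at $h=h_z$.

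Let $g\in\cH$ depend on $\omega$ but not on $z$. Then
\[
\la g,\J h_z(t)\ra=(\sa(t)g)(y_z(t))+\int_0^t\big(\sa(s)J(t,s)^*g\big)(y_z(s))\,ds .
\]
Every $g'\in\cH$ satisfies $|g'(y_z(s))|\le K\|r_xg'\|_\cB$. Therefore \eqref{loc} gives
\begin{equation}\label{bessel}
N\,\E_z\la g,\J h_z(t)\ra^2\le K\|g\|^2,\qquad N\,\E_z\la g,\J h_z(t)\ra^4\le\ep\|g\|^4 .
\end{equation}

\begin{lemma}\label{insert}
We have $\sup_t\|\psi_z-\J h_z\|=O_2(\ep)$ and $\|\tilde J(t,s)-J(t,s)\|=O_2(\ep)$.
\end{lemma}

\begin{proof}
Put $\gamma_\nu=\max_j|r_{x_j}\J h_z|_\nu$. Apply the second bound in \eqref{bessel} to $g=\se_{x_j+u}$, integrate against $w(u)\,du\,\nu(dt)$, and sum over the at most $2N$ particles. This gives $\E\gamma_\nu^4\le\ep$ for each $\nu$ of mass at most $K$.

We have $\psi_z-\J h_z=\J\big(\mathcal N(\vp+\psi_z)-\mathcal N(\vp)-\M\psi_z\big)$. By regularity and \eqref{sample}, up to time $t$ its norm is at most $K(\sum_j|r_{x_j}\psi_z|_{\nu_t}^4)^{1/2}$, where $\nu_t$ is the Lebesgue measure on $[0,t]$. Let $E(t)=\sup_{s\le t}\|\psi_z-\J h_z\|$ and $\nu=\nu_{\mu T}$. Splitting $\psi_z$ into $\J h_z$ and the rest, we find
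\[
E(t)\le K\gamma_\nu+KE(t)^2,\qquad E(0)=0 .
\]
By continuity, $E\le2K\gamma_\nu$ whenever $4K^2\gamma_\nu<1$. The complementary event has probability at most $\ep$, and there $E\le K$. This proves the first claim.

It follows that $\max_j|r_{x_j}\psi_z|_\nu=O_2(\ep)$ for each $\nu$. Let $\tilde\M=\mathcal N'(\vp+\psi_z)$. By \eqref{Mker}, $\|\tilde M(t,s)-M(t,s)\|\le K\max_j|r_{x_j}\psi_z|_\nu$. The second claim follows from $\tilde\J-\J=\tilde\J(\tilde\M-\M)\J$.
\end{proof}

\begin{lemma}\label{var}
Let $|\Psi(\omega)|\le K(1+|\omega|)$. Suppose that for $\omega+z\in\cG$
\[
\Psi(\omega+z)-\Psi(\omega)=\ell_\omega(\psi_z)+O(K/N),
\]
where $\ell_\omega$ is linear, independent of $z$, and $|\ell_\omega(\psi)|\le KN^{-1/2}\sup_t\|\psi\|$. Then $\Var\Psi\le\ep$.
\end{lemma}

\begin{proof}
The functional $\ell_\omega$ is an $\cH$-valued measure in time of total variation at most $KN^{-1/2}$. By \eqref{bessel}, $N\E|\ell_\omega(\J h_z)|^2\le K/N$. By Lemma \ref{insert}, $N\E|\ell_\omega(\psi_z-\J h_z)|^2\le\ep$. Now use \eqref{poisson}.
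\end{proof}

The operator $J$ need not be close to its mean. The next lemma shows that its local part is.

\begin{lemma}\label{selfav}
\begin{enumerate}
\item[(a)] For a deterministic multiplier $\sm$ with $\|\sm\|\le K$ and any $u,u'$, we have $\Var\la\se_u,J(t,s)\sm\,\se_{u'}\ra\le\ep$.
\item[(b)] Let $G$ be regular and bounded by $K$, with values in the Hilbert--Schmidt operators on $\cB$. Then $O=n\int r_x^*G(r_x\vp)r_x\,dx$ satisfies $\|O\|\le K$ and $\E\|O-\E O\|_\HS^2\le N\ep$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We first show that Lemma \ref{var} applies to $\Psi=N^{-1}\tr(J(t,s)\Pi)$ for deterministic $\Pi$ with $\|\Pi\|\le K$. Let $\J^+$ and $\M+\delta\M$ be the operators of the system $\omega+z$. Then
\[
\J^+-\J=\J\,\delta\M\,\J+\J\,\delta\M\,\J^+\delta\M\,\J .
\]
Expanding \eqref{Mker}, write $\delta M=M_1[\psi_z]+M_2$. The first term is linear, and by \eqref{sample}
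\[
\|M_1[\psi](t,s)\|_\HS\le K\Big(\sum_j|r_{x_j}\psi|_\nu^2\Big)^{1/2}\le K\sup_t\|\psi\| .
\]
The second consists of the term of particle $z$ and the Taylor remainders, each of bounded rank. Its trace norm is at most $K+K\sum_j|r_{x_j}\psi_z|_\nu^2\le K$. Hence $\|\delta M\|_\HS\le K$, and the term quadratic in $\delta\M$ also has trace norm at most $K$. Since $\|\Pi\|_\HS\le K\sqrt N$, the hypothesis of Lemma \ref{var} holds.

Now consider the stationary field $Z(x)=\la\se_{x+u},J(t,s)\sm\,\se_{x+u'}\ra$. Its Fourier coefficients are
\[
\hat Z(m)=\frac1N\sum_{k-k'=2\pi m/L}J_{kk'}\,\sm_{k'}\,e^{ik\cdot u-ik'\cdot u'},
\]
and $\Var Z(0)=\sum_m\Var\hat Z(m)$. Each $\hat Z(m)$ has the form just treated. For $m_0\geq1$, Cauchy--Schwarz and Lemma \ref{shell}(i) give
\[
\sum_{|m|>m_0}|\hat Z(m)|^2\le\frac{K\|J\|_\HS^2}{Nm_0}\le\frac K{m_0}.
\]
Thus $\Var Z(0)\le m_0^3\ep+K/m_0$. Take for $m_0$ a small power of $R$.

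(b) The norm bound follows from \eqref{loc}. Let $\hat G(m)$ be the Fourier coefficients of $x\mapsto G(r_x\vp)$. For $k-k'=2\pi m/L$,
\[
O_{kk'}=\la e^{ik\cdot},\hat G(m)e^{ik'\cdot}\ra_\cB .
\]
Since $L^{-3}\int|r_x\psi|_\nu^2dx\le KN^{-1}\sup_t\|\psi\|^2$, Lemma \ref{var} applies to each $O_{kk'}$. So the pairs with $|m|\le m_0$ contribute at most $m_0^3N\ep$. For the others, use $|O_{kk'}|\le\|\hat G(m)\|_\HS$, Lemma \ref{shell}(i) and Parseval's identity. They contribute at most $KN/m_0$, and we conclude as before.
\end{proof}

\subsection{The friction term and the Gaussian field}

Let $\bar J_k(t,s)$ be the symbol of $\bar J=\E J$. It vanishes unless $t\in I_k$. For a path $Y$ define
\[
P_k(t,ds)=a_k(t)\delta_t(ds)+\bar J_k(t,s)a_k(s)\,ds,\qquad\Gamma[Y](t,u)=\frac1N\sum_k\int_{[0,t]}P_k(t,ds)\,e^{ik\cdot(u-Y_s)} .
\]
This is the mean field of a particle together with its screening cloud. Let $Y=Y(v,g)$ solve
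\begin{equation}\label{tagged}
\ddot Y_t=F\big(g(t)+\Gamma[Y](t),Y_t\big),\qquad Y_0=0,\quad\dot Y_0=v .
\end{equation}
We use it with $g=r_x\vp$. The law of $Y$ does not depend on $x$. Define
\[
C_k(t,s)=\E\,e^{-ik\cdot(Y_t-Y_s)},\qquad Q_k(t,s)=\E\Big[-ik\cdot\frac{\partial Y_t}{\partial g(s)}[e^{ik\cdot}]\;e^{-ik\cdot Y_t}\Big].
\]
We write $C(t,s)$ and $Q(t,s)$ for the corresponding multipliers. Let $P^0_k$ be the kernel of the Volterra series $a_k+a_kQ_ka_k+a_kQ_ka_kQ_ka_k+\cdots$, and put
\[
\Sigma_k(t,s)=\iint P_k^0(t,dt')\,C_k(t',s')\,\overline{P^0_k}(s,ds').
\]

Let $T_*\le\mu T$ be the largest time such that, for $s\le t\le T_*$,
\begin{equation}\label{boot}
\frac1N\sum_k|\bar J_k(t,s)|\,a_k(s)\le1,\qquad\max_{k\in\cZ}|Q_k(t,s)|\le2\tau_0\ \text{ if }t-s\le\tau_0 .
\end{equation}
These quantities are continuous and vanish at $t=s$, so $T_*>0$. We work on $[0,T_*]$ until Lemma \ref{tails} shows that $T_*=\mu T$.

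The first bound makes $\Gamma$ and its derivatives in $Y$ bounded in the uniform norm. Hence $Y$ has the regularity properties of $Y^0$. The second bound and \eqref{active} show that $\Sigma_k(t,s)$ and the density of $P_k^0-a_k\delta_t$ are bounded by $C\,\mathbf 1\{t,s\in I_k\}$.

\begin{proposition}\label{cavity}
The following hold on $[0,T_*]$.
\begin{enumerate}
\item[(i)] $\|r_x\psi_z(t)-\Gamma[Y_z](t)\|_\cB=O_2(\ep)$ and $\sup_t(|Y_z-Y|+|\dot Y_z-\dot Y|)=O_2(\ep)$.
\item[(ii)] The densities of $P_k-P_k^0$ satisfy $N^{-1}\sum_k|(P_k-P^0_k)(t,s)|\le\ep$.
\item[(iii)] For every real regular $G$ with $|G(0)|\le K$, and every $u\in\R^3$,
\[
\E\big[\vp(t,u)\,G(r_0\vp)\big]=\E\,G'(r_0\vp)\Big[(s,y)\mapsto\frac1N\sum_k\Sigma_k(s,t)e^{ik\cdot(y-u)}\Big]+O(\ep).
\]
\end{enumerate}
\end{proposition}

Part (iii) is the integration by parts formula of a Gaussian field with covariance given by $\Sigma$.

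\begin{proof}
(i) We have $\se_{x+y}=\int\kappa(y-u')\se_{x+u'}du'$. For $|y|\le d_0$, the function $\kappa(y-u')$ and its gradient are bounded by $K\la u'\ra^{-4}$. Lemma \ref{selfav}(a) therefore gives
\begin{equation}\label{react}
\sup_{|y|\le d_0,\ |\alpha|\le1}\big\|r_x(J-\bar J)(t,s)\,\sa(s)\,\partial^\alpha\se_{x+y}\big\|_\cB=O_2(\ep).
\end{equation}
As $r_x(I+\bar J)h_z=\Gamma[Y_z]$, the first claim follows from Lemma \ref{insert}. Consequently $Y_z$ solves \eqref{tagged} up to $O_2(\ep)$, and Gronwall's lemma gives the second.

(ii) Let $\xi_j(t,s):\cH\to\R^3$ map $h$ to the linearized displacement of particle $j$ under the forcing $h\delta_s$. Then $J(t,s)=\sa(t)\sum_j\partial\se_{y_j(t)}\cdot\xi_j(t,s)$. By the Mecke formula,
\begin{equation}\label{Jbar}
\bar J(t,s)=\sa(t)\,N\,\E\big[\mathbf 1_{\omega+z\in\cG}\;\partial\se_{y_z(t)}\cdot\xi_z(t,s)\big].
\end{equation}
Write $\xi=\xi_z(\cdot,s)h$. The linearized field of the system $\omega+z$ is $\tilde\J(h\delta_s+\sa\,\partial\se_{y_z}\cdot\xi)$. Hence
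\[
\ddot\xi=\partial_yF\,\xi+\partial_gF\big[r_x\tilde\J(h\delta_s)+r_x\tilde\J(\sa\,\partial\se_{y_z}\cdot\xi)\big],
\]
with the derivatives of $F$ taken at $(r_x\vp+r_x\psi_z,Y_z)$. We make three replacements. By Lemma \ref{insert}, $\tilde\J$ becomes $\J$. By \eqref{react}, the last term in the bracket becomes $\Gamma'[Y_z]\xi$. By (i), $Y_z$ becomes $Y$ and $r_x\psi_z$ becomes $\Gamma[Y]$. Since $|\xi|\le K\|h\|$, each error is bounded by $\|h\|$ times an $O_2(\ep)$ quantity independent of $h$.

The resulting equation is the linearization of \eqref{tagged} in the direction $r_x\J(h\delta_s)$. By Gronwall's lemma, $\xi_z(t,s)$ differs from $h\mapsto Y_t'[r_x\J(h\delta_s)]$ by $O_2(\ep)$ in norm. Let
\[
\rho_*(t)=N\,\E_z\,\se_{x+Y_t(v,r_x\vp)},
\]
and let $\mathsf Q(t,s)$ be the kernel of the derivative of $\rho_*$ with respect to $\vp$. The operators inside the expectation in \eqref{Jbar} have rank at most three. Therefore, up to an error of trace norm $N\ep$,
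\[
\bar J(t,s)=\sa(t)\,\E\Big[\mathsf Q(t,s)+\int_s^t\mathsf Q(t,s')J(s',s)\,ds'\Big].
\]
Lemma \ref{selfav}(b) applies to $\mathsf Q$, and $\E\mathsf Q=Q$. Since $\|J\|_\HS\le K\sqrt N$, replacing $\mathsf Q$ by $Q$ costs another $N\ep$ in trace norm. Taking diagonal entries,
\[
\bar J_k(t,s)=a_k(t)\Big(Q_k(t,s)+\int_s^tQ_k(t,s')\bar J_k(s',s)\,ds'\Big)+E_k(t,s),\qquad\sum_k|E_k(t,s)|\le N\ep .
\]
For $t,s\in I_k$, this Volterra equation has a bounded kernel on an interval of bounded length. Multiplying by $a_k(s)$ and using Gronwall's lemma proves (ii).

(iii) Let $\rho(t)=\sum_j\se_{y_j(t)}$. Let $\ell=\sm\se_u$, where $\sm$ is a deterministic multiplier on $\cH$ with $\|\sm\|\le K$. The Mecke formula gives
\[
\E\big[\la\ell,\rho(t)\ra G(r_0\vp)\big]=N\,\E\big[\ell(y_z(t))\,G(r_0\vp+r_0\psi_z)\big].
\]
We have $N\E_z\,\ell(y_z(t))^2\le K$. The joint law of $(\omega,z)$ is translation invariant, so \eqref{loc} and Lemma \ref{insert} yield
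\[
N\,\E|r_0\psi_z|_\nu^4\le\ep,\qquad N\,\E|r_0(\psi_z-\J h_z)|_\nu^2\le\ep .
\]
Expanding $G$ and using Cauchy--Schwarz, we get
\begin{equation}\label{mecke2}
\E\big[\la\ell,\rho(t)\ra G\big]=\E\big[\la\ell,N\E_z\se_{y_z(t)}\ra G\big]+\E\,G'\big[r_0\J\big(\sa\,\mathsf C(\cdot,t)\ell\big)\big]+O(\ep),
\end{equation}
where $\mathsf C(s,t)=N\E_z\,\se_{y_z(s)}\otimes\se_{y_z(t)}$.

\emph{The first term.} By duality and \eqref{loc},
\[
\|N\E_z\se_{y_z(t)}-\rho_*(t)\|^2\le KN\,\E_z|Y_z(t)-Y_t|^2,
\]
and the mean of the right side is at most $N\ep$. Next write $Q\vp(t)=\int_0^tQ(t,s)\vp(s)ds$. Adding a particle $z$ changes the centered variable $\rho_*(t)-Q\vp(t)$ by
\[
\int_0^t(\mathsf Q-Q)(t,s)\psi_z(s)\,ds+O\Big(K\Big(n\int|r_{x'}\psi_z|_\nu^4\,dx'\Big)^{1/2}\Big).
\]
The remainder is $O(\ep)$ by \eqref{loc}. In the integral, $\psi_z$ may be replaced by $\J h_z$ up to $O_2(\ep)$. Summing \eqref{bessel} over a basis gives $N\E_z\|O\J h_z(s)\|^2\le K\|O\|_\HS^2$ for any $O$ independent of $z$. The Poincar\'e inequality and Lemma \ref{selfav}(b) now show that
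\[
\E\|\rho_*(t)-Q\vp(t)\|^2\le N\ep .
\]
Moreover $\E G^2\le K$, by \eqref{stat} and the bound $\|\vp\|^2\le KN$ from \eqref{sample}. By \eqref{stat}, the first term of \eqref{mecke2} is thus $\E[\la\ell,Q\vp(t)\ra G]+O(\ep)$.

\emph{The second term.} Replacing $y_z$ by $x+Y$ changes $\mathsf C$ by an operator of norm at most $K$ and mean trace norm at most $N\ep$. Together with Lemma \ref{selfav}(b), this gives $\E\|\mathsf C-C\|_\HS^2\le N\ep$. By \eqref{stat}, $\|(\mathsf C-C)\ell\|=O_2(\ep)$. After replacing $\mathsf C$ by the multiplier $C$, we may replace $J$ by $\bar J$ by Lemma \ref{selfav}(a), and then $P$ by $P^0$ by (ii).

For $\zeta=\rho-Q\vp$ we have therefore shown
\[
\E\big[\la\ell,\zeta(t)\ra G\big]=\E\,G'\Big[s\mapsto r_0\int P^0(s,ds')\,C(s',t)\ell\Big]+O(\ep).
\]
Finally, $\vp=\sa\zeta+\sa Q\vp$ means $\vp(t)=\int P^0(t,dt')\zeta(t')$. Apply the last identity at time $t'$ with $\ell=P^0(t,dt')^*\se_u$ and integrate in $t'$.
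\end{proof}

\begin{lemma}\label{tails}
We have $T_*=\mu T$. Moreover:
\begin{enumerate}
\item[(i)] $\vp=\vp^\flat+\vp^\sharp$, where $|\vp^\flat|\le\sqrt{\log R}$, $\E\exp(c\mu\,\vp^\flat(t,u)^2)\le C$ and $\vp^\sharp(t,u)=O_2(\ep)$.
\item[(ii)] $\ddot Y_t=-\nabla(r_x\vp+\Gamma[Y])(t,Y_t)+O_2(\ep)$ and $\E|\ddot Y_t|^2\le C\mu^{-2/3}$.
\item[(iii)] For $0\le t-s\le\tau_0$ and $k\in\cZ$, up to errors $O(\mu^{-1/3})$ in $L^2(\mathbb P)$,
\[
\frac{\partial Y_t}{\partial g(s)}[e^{ik\cdot}]=-ik(t-s)e^{ik\cdot Y_s},\qquad\frac{\partial\dot Y_t}{\partial g(s)}[e^{ik\cdot}]=-ik\,e^{ik\cdot Y_s}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first work on $[0,T_*]$. By \eqref{active}, $0\le N^{-1}\sum_k\Sigma_k(t,t)\le C/\mu$. Put $Z=c\sqrt\mu\,\vp(t,0)$ with $c$ small. Let $l=c'\log R$, and let $g$ be the odd function with $g'(y)=\exp\min(y^2,l)$. Apply Proposition \ref{cavity}(iii) to $G=e^{-l}g(Z)$. For small $c'$ it gives
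\[
\E[Zg(Z)]\le\tfrac1{20}\E g'(Z)+1 .
\]
Integrating $g'$ over $[y-1/y,y]$ for $y\ge1$ shows that $g'(y)\le e+8yg(y)$ for all $y$. Hence $\E[Zg(Z)]$ and $\E g'(Z)$ are bounded. If $y^2>4l$, then $yg(y)\ge e^ly^2/2$. Splitting $\vp$ according to whether $Z^2\le4l$, and using stationarity, proves (i).

Let $m^\flat_t=\sup_{|y|\le d_0}m(\vp^\flat(t),x+y)$, and define $m^\sharp_t$ likewise. Up to a constant, the supremum may be taken over integer points. By (i) and Jensen's inequality,
\begin{equation}\label{mflat}
m_t^\flat\le\sqrt{\log R},\qquad\E\exp\big(c\mu(m^\flat_t)^2\big)\le Cd_0^3,\qquad m_t^\sharp=O_2(\ep).
\end{equation}
By Proposition \ref{cavity}(ii), $\Gamma$ and its derivative in $Y$ are $O(1/\mu)$. Thus $m_t:=m_t^\flat+m_t^\sharp+C/\mu$ bounds the local norm that occurs in \eqref{tagged}. Let $\bar m_t=\min(m_t,\Lambda)$. Since $d_0$ is a fixed power of $\mu$ and $e^{C\Lambda}\le K$, \eqref{mflat} implies, for each fixed $C_1$,
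\[
\E\big[m_t^2\mathbf 1_{m_t>\Lambda}\big]\le\ep,\qquad\E\big[\bar m_t^2e^{C_1\bar m_t}\big]\le C\mu^{-2/3}.
\]
With \eqref{F}, this proves (ii).

The response $\xi_t$ in (iii) has $\xi_s=0$ and $|\dot\xi_s|\le C$, and $\dot\xi_s=-ike^{ik\cdot Y_s}$ if $m_s\le\Lambda$. Also $|\ddot\xi_t|\le C\bar m_t\sup_{[s,t]}|\xi|$. Hence $|\dot\xi_t-\dot\xi_s|\le CIe^{CI}$ with $I=\int_s^t\bar m$, and (iii) follows by Jensen's inequality.

Consequently $|Q_k(t,s)|\le\tau_0+o(1)$ for $t-s\le\tau_0$. The first quantity in \eqref{boot} is $O(1/\mu)$ by Proposition \ref{cavity}(ii). Both inequalities in \eqref{boot} are therefore strict, and $T_*=\mu T$.
\end{proof}

\section{Proofs}\label{s:proofs}

\subsection{The kinetic limit of the truncated dynamics}\label{ss:kin}

We prove Theorem \ref{fixedtau} with the velocities $\dot y_j$ of \eqref{trunc} in place of $W_j$.

\medskip\noindent\emph{Step 1: the flux.} Take $x=0$, and let $\ff_t$ be the law of $V_t=\dot Y_t$. Let $\phi$ have bounded derivatives of all positive orders. By Lemma \ref{tails}(ii),
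\[
\frac d{dt}\E\phi(V_t)=-\int\E\big[\vp(t,u)\,\nabla\kappa(Y_t-u)\cdot\nabla\phi(V_t)\big]du-\E\big[\nabla\Gamma[Y](t,Y_t)\cdot\nabla\phi(V_t)\big]+O(\ep).
\]
For each $v$, the functional $\la u\ra^4\nabla\kappa(Y_t-u)\cdot\nabla\phi(V_t)$ is regular. By Proposition \ref{cavity}(iii), the first term equals, up to $O(\ep)$,
\[
\frac1N\sum_k\int_0^t\Sigma_k(s,t)\,\E\,\frac{\partial}{\partial g(s)}\Big(ik\cdot\nabla\phi(V_t)\,e^{-ik\cdot Y_t}\Big)[e^{ik\cdot}]\,ds .
\]
Only $CN/\mu$ modes and times $t-s\le\tau_0$ contribute. We insert Lemma \ref{tails}(iii) and $Y_t-Y_s=(t-s)V_t+O(\mu^{-1/3})$, and use $\Sigma_{-k}(s,t)=\Sigma_k(t,s)$. This gives
\begin{multline}\label{flux}
\frac d{dt}\int\phi\,d\ff_t=\frac1N\sum_k\int\bigg[\int_0^t\Sigma_k(t,s)\,\nabla\cdot\big(k\otimes k\,e^{i(t-s)k\cdot v}\nabla\phi\big)ds\\
-ik\cdot\nabla\phi\int P_k^0(t,ds)\,e^{i(t-s)k\cdot v}\bigg]\ff_t(dv)+O(\mu^{-4/3}).
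\end{multline}
The right side is $O(1/\mu)$. The choice $\phi=\la v\ra$ bounds the first moments. Hence the curves $t\mapsto\ff_{\mu t}$ are tight and equicontinuous on $[0,T]$.

\medskip\noindent\emph{Step 2: the coefficients.} Let $t\ge\tau_0$, $t\in I_k$ and $\theta=k/|k|$. For $t',s'\in[t-\tau_0,t]$, Lemma \ref{tails} gives
\[
C_k(t',s')=\hat\ff_t((t'-s')\theta)+O(\mu^{-1/3}),\qquad Q_k(t',s')=\varrho_\theta(t'-s')+O(\mu^{-1/3}),
\]
where $\varrho$ is formed from $\ff_t$ and $s'\le t'$ in the second formula. Also $a_k(t-r)=a(\lambda_k(t)+r/\tau)+O(\ep)$. Since $P^0_k=a_k+P_k^0Q_ka_k$, the measure $P_k^0(t,t-dr)$ equals $p_{\lambda_k(t),\theta}(dr)$ up to $O(\mu^{-1/3})$.

The $k$-th term of \eqref{flux} is therefore $\Theta_t(\lambda_k(t),\theta)+O(\mu^{-1/3})$, where $\Theta_t$ is the integrand obtained by inserting \eqref{defA} in
\[
\iint\Theta_t(\lambda,\theta)\,d\lambda\,d\theta=\int\big(\nabla\cdot(A^\tau[\ff_t]\nabla\phi)+b^\tau[\ff_t]\cdot\nabla\phi\big)\,d\ff_t .
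\]
It is bounded and supported in $\lambda\in\operatorname{supp}a$. By Step 1 it is Lipschitz in $(t/\mu,\theta)$. Write $\lambda_k(s)=|k|(s_k-s)/\tau$ with $s_k=\tau R(1-1/|k|)$. Integrating each mode in time,
\begin{align*}
\int_0^{\mu t}\frac1N\sum_k\Theta_s\Big(\lambda_k(s),\frac k{|k|}\Big)ds&=\frac\tau N\sum_{0\le s_k\le\mu t}\int\Theta_{s_k}\Big(\lambda,\frac k{|k|}\Big)d\lambda+o(1)\\
&=\int_0^t\iint\Theta_{\mu s}\,d\lambda\,d\theta\,ds+o(1).
\end{align*}
The last step is a Riemann sum in $(s_k/\mu,k/|k|)$ of mesh $O(1/\mu)$; its normalization comes from $(2\pi)^3nR=\mu$. Every limit point of $\ff_{\mu t}$ thus solves \eqref{BLtau}. This also proves existence.

\medskip\noindent\emph{Step 3: uniqueness.} Let $d$ be the distance dual to $C^2_b$. The coefficients $A^\tau[f]$ and $b^\tau[f]$ are bounded in every $C_b^j$. They depend only on $\hat f$ in $\{|\xi|\le\tau_0\}$, and are Lipschitz in $f$ for the distance $d$. Let $f,f'$ be two solutions. The backward equation
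\[
\partial_s\phi+\nabla\cdot(A^\tau[f']\nabla\phi)+b^\tau[f']\cdot\nabla\phi=0
\]
has smooth bounded coefficients and a nonnegative diffusion matrix. By Oleinik's estimates \cite[Section 3.2]{SV}, for smooth final data it has a classical solution with $\|\phi_s\|_{C^2_b}\le C\|\phi_t\|_{C^2_b}$. Testing $f-f'$ against it gives $d(f_t,f'_t)\le C\int_0^td(f_s,f'_s)ds$. Hence $f=f'$, and $\ff_{\mu t}\to f^\tau(t)$ uniformly on $[0,T]$. The same argument gives uniqueness for the linear equation with prescribed coefficients.

\medskip\noindent\emph{Step 4: the empirical measure.} Let
\[
\Psi=\frac1N\sum_j\phi(\dot y_j(t))=\frac1N\sum_j\phi\big(\dot Y^0_t(v_j,r_{x_j}\vp)\big).
\]
By regularity and \eqref{sample}, Lemma \ref{var} applies, so $\Var\Psi\le\ep$. By the Mecke formula and Proposition \ref{cavity}(i), $\E\Psi=\int\phi\,d\ff_t+O(\ep)$. Since $|\ddot y_j|\le C\Lambda$, a grid of $K$ times suffices to make the convergence uniform in $t$.

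\medskip\noindent\emph{Step 5: the tagged particle.} Multiply $\phi(V_t)$ in Step 1 by $G=\prod_{i\le l}\phi_i(V_{\mu t_i})$, where $0\le\phi_i\in C_b^\infty$ and $t_1<\dots<t_l$. For $t>\mu t_l+\tau_0$ the derivative of $G$ does not contribute, because $\Sigma_k(s,t)=0$ for $s\le\mu t_l$. The remaining interval of length $\tau_0$ contributes $o(1)$ by Lemma \ref{tails}(ii). Hence every limit of $\E[G;V_{\mu t}\in\cdot]$ solves, for $t\ge t_l$, the linear equation with the coefficients of $f^\tau$. Induction on $l$ identifies the finite-dimensional distributions. Proposition \ref{cavity}(i) transfers the result to $\dot y_z$.

\subsection{Removal of the truncation}\label{ss:energy}

Let $y_j^*$ solve the true equations \eqref{comoving}, and put $\xi_j=y_j^*-y_j$. We show that
\begin{equation}\label{close}
\E\Big[\mathbf 1_\cG\sup_t\frac1N\sum_j|\dot\xi_j|^2\Big]\le\ep .
\end{equation}
Together with Section \ref{ss:kin}, and the Mecke formula for the tagged particle, this proves Theorem \ref{fixedtau}. The difficulty is that we have no useful bound on the individual displacements $\xi_j$.

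\medskip\noindent\emph{Step 1: arbitrary displacements.} For $h\in\cH$ set
\[
\cP_x(h)=\sup_{d\ge d_0}\frac1d\sup_{B(x,d)}|h|,\qquad\cP_j=\cP_{x_j},\qquad\mathcal L_j(h)=\sup_{B(x_j,2d_0)}|\nabla h|+4\cP_j(h).
\]
Distinguish the cases $|\xi_j|\le d_0$ and $|\xi_j|>d_0$, and sum \eqref{sieve} over dyadic $d\le L$. On $\cG$ this gives
\begin{equation}\label{peetre}
|h(y_j^*)-h(y_j)|\le\mathcal L_j(h)|\xi_j|,\qquad\sum_j\mathcal L_j(h)^2\le\mu^C\log R\,\|h\|^2 .
\end{equation}
The power $d^2$ in \eqref{sieve} is essential here. Since $h=\kappa*h$, we also have $\mathcal L_j(h)+\mathcal L_j(\nabla h)\le Cd_0\cP_j(h)$.

\medskip\noindent\emph{Step 2: exceptional particles.} Call $j$ \emph{bad} if $\sup_t\cP_j(\vp(t))>\log R$. Set
\[
\mathsf r_j=F(\vp,y_j)+\nabla\vp(y_j),\qquad\mathsf b^2=\sum_{j\text{ bad}}\sup_t\big(\cP_j(\vp)^2+\cP_j(\partial_t\vp)^2\big).
\]
We claim that
\begin{equation}\label{bad}
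\E\,\mathbf 1_\cG\Big(\mathsf b^2+\int_0^{\mu T}\sum_j|\mathsf r_j|^2dt\Big)\le N\ep .
\end{equation}
By \eqref{mflat} and Proposition \ref{cavity}(i), $m(\vp+\psi_z,y_z)\le\Lambda/2+O_2(\ep)$. As $|\mathsf r_j|\le Cm\mathbf 1_{m>\Lambda}$ with $m=m(\vp,y_j)$, the Mecke formula gives the bound for $\mathsf r_j$.

Lemmas \ref{shell}(iii) and \ref{tails}(i) give $\cP_x(\vp(t))\le\mu^C\sqrt{\log R}+O_2(\ep)$. Also $\cP_x(\psi_z(t))\le C+O_2(\ep)$. Indeed, $\|\psi_z\|_\infty\le K$ handles radii $d\ge K$, and Proposition \ref{cavity}(i) handles smaller radii. By the Mecke formula, $u_j=(\cP_j(\vp)-\frac12\log R)_+$ satisfies $\E\sum_ju_j(t)^2\le N\ep$.

On $\cG$, \eqref{sample} and \eqref{peetre} give $\sum_j\cP_j(\partial_t^i\vp)^2\le KN$ for $i\le2$. Since
\[
\sup_tu_j^2\le C\int u_j^2\,dt+2\int u_j\,\cP_j(\partial_t\vp)\,dt,
\]
we get $\E\mathbf 1_\cG\sum_j\sup_tu_j^2\le N\ep$. For bad $j$ we have $\sup_t\cP_j(\vp)\le2\sup_tu_j$, which bounds the first part of $\mathsf b^2$. For the second part, comparison with a difference quotient of step $\delta$ gives
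\[
\sup_t\cP_j(\partial_t\vp)^2\le8\delta^{-2}\sup_t\cP_j(\vp)^2+2\delta\int\cP_j(\partial_t^2\vp)^2dt .
\]
Taking $\delta=R^{-c}$ with $c$ small proves \eqref{bad}.

\medskip\noindent\emph{Step 3: the modulated energy.} Let $\varsigma=\sum_j(\se_{y_j^*}-\se_{y_j})$ and $g=\sa\varsigma$, and write $|\cdot|$ for the $\ell^2$ norm. Define
\[
\mathcal E=\tfrac12|\dot\xi|^2+\tfrac12\la\sa\varsigma,\varsigma\ra .
\]
Both terms are nonnegative, since $a\ge0$. When we differentiate, the terms $\dot\xi_j\cdot\nabla g(y_j^*)$ cancel:
\[
\dot{\mathcal E}=\tfrac12\la\dot\sa\varsigma,\varsigma\ra+\sum_j\dot y_j\cdot\big(\nabla g(y_j^*)-\nabla g(y_j)\big)-\sum_j\dot\xi_j\cdot\big(\nabla\vp(y_j^*)-\nabla\vp(y_j)\big)-\sum_j\dot\xi_j\cdot\mathsf r_j .
\]
Put $\gamma^2=\mu^C(\log R)^{3/2}$. By duality, \eqref{peetre} gives $\|\varsigma\|^2\le\mu^C\log R\,|\xi|^2$. Using $|\dot y_j|\le d_0$ and \eqref{peetre} again, the first two terms are at most $\gamma^2|\xi|^2$. In the third term, the particles that are not bad contribute at most $\gamma^2|\xi||\dot\xi|$.

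For bad particles put $\mathcal T_j[h]=h(y_j^*)-h(y_j)-\nabla h(y_j)\cdot\xi_j$. Then $|\mathcal T_j[h]|\le2\mathcal L_j(h)|\xi_j|$ and
\[
\frac d{dt}\mathcal T_j[\vp]=\dot\xi_j\cdot\big(\nabla\vp(y_j^*)-\nabla\vp(y_j)\big)+\mathcal T_j[\partial_t\vp+\dot y_j\cdot\nabla\vp].
\]
The sums over bad $j$ of $\mathcal T_j[\vp]$ and of the last term are bounded by $Cd_0^2\mathsf b|\xi|$. For a large constant $C_1$, set
\[
\mathcal F=\mathcal E+\sum_{j\text{ bad}}\mathcal T_j[\vp]+\gamma^2|\xi|^2+C_1d_0^4\mathsf b^2 .
\]
Then
\[
\mathcal F\ge\tfrac12\big(|\dot\xi|^2+\gamma^2|\xi|^2+d_0^4\mathsf b^2\big),\qquad\dot{\mathcal F}\le C\gamma\mathcal F+\sum_j|\mathsf r_j|^2 .
\]
Since $\mathcal F(0)\le K\mathsf b^2$ and $e^{C\gamma\mu T}\le K$, Gronwall's lemma and \eqref{bad} give \eqref{close}. This completes the proof of Theorem \ref{fixedtau}.\qed

\subsection{The limit $\tau\to\infty$}\label{ss:pde}

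We prove Theorem \ref{pde}. Constants are now independent of $\tau$, and we include $\tau=\infty$ with $a^\infty=a$. The dielectric function contains $\nabla f$. As in the local theory of \cite{DW}, we must show that this causes no loss of derivatives.

Let $h$ be a probability density, or a difference of two, with bounded first moments. Then $\hat h$ is bounded and Lipschitz. Integrating $|\hat h|^2$ over a ball of radius $c|\hat h(\xi)|$ around $\xi$ gives
\begin{equation}\label{point}
|\hat h(\xi)|\le C\|h\|_{H^7}^{2/5}\la\xi\ra^{-14/5}.
\end{equation}
In particular, the kernels $\varrho_\theta$ of $f(t)$, for $t\le T$ and $\theta\in S^2$, form a compact subset of $L^1(\R_+)$. For a small $\delta_0>0$, let $\mathcal U$ be the set of probability densities $g$ such that, for some $t\le T$,
\[
\|g-f(t)\|_{H^7}\le1,\qquad|\hat g-\hat f(t)|\le\delta_0\la\xi\ra^{-14/5}.
\]
On $\mathcal U$, the norm $\|\la r\ra^2\hat g(r\theta)\|_{L^2(dr)}$ is bounded uniformly in $\theta$. Put $\|h\|_*^2=\int(1+|\xi|^{-2})|\hat h|^2d\xi$, and write $\mathsf A^\tau=(A^\tau,b^\tau)$.

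\begin{lemma}\label{coef}
For $\delta_0$ small, $\tau$ large, $g,g'\in\mathcal U$ and $0\le j\le8$,
\begin{gather*}
\|\mathsf A^\tau[g]\|_{W^{2,\infty}}\le C,\qquad\|\nabla^{j+1}\mathsf A^\tau[g]\|_2\le C(1+\|g\|_{H^j}),\\
\|\nabla(\mathsf A^\tau[g]-\mathsf A^\tau[g'])\|_2\le C\|g-g'\|_*,\qquad\lim_{\tau\to\infty}\|\nabla(\mathsf A^\tau[g]-\mathsf A^\infty[g])\|_2=0 .
\end{gather*}
Moreover $\mathsf A^\tau[g]$ vanishes at infinity.
\end{lemma}

\begin{proof}
Write $\sigma_r=a^\tau(\lambda+r/\tau)$ and $\mathcal Vh=h-\sigma_r\,(\varrho*h)$. We first show that
\begin{equation}\label{volt}
\|h\|_{L^p(0,r_0)}\le C\|\mathcal Vh\|_{L^p(0,r_0)}\qquad(p=1,2;\ r_0>0).
\end{equation}
Let $\varrho$ belong to the compact set above. The Paley--Wiener theorem \cite[Theorem 2.4.1]{GLS} says that a kernel in $L^1(\R_+)$ has a resolvent in $L^1(\R_+)$ if its Laplace transform omits the value $1$ on the closed half-plane. By \eqref{penrose}, there is thus $k_\sigma\in L^1$ with $k_\sigma=\sigma\varrho+\sigma k_\sigma*\varrho$, for $0\le\sigma\le\max a$. It depends smoothly on $(\sigma,\varrho)$. Hence the majorants $\bar k=\int_0^{\max a}|\partial_\sigma k_\sigma|d\sigma\ge|k_\sigma|$ form a compact subset of $L^1$.

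Let $\Pi h(r)=h(r)+(k_{\sigma_r}*h)(r)$. This operator is bounded on $L^p$. The kernel of $\Pi\mathcal V-I$ is dominated by the convolution kernel $(\bar k\varpi_\tau)*|\varrho|$, where
\[
\varpi_\tau(r)=\sup_\lambda|a^\tau(\lambda+r/\tau)-a^\tau(\lambda)| .
\]
The function $\varpi_\tau$ is bounded and tends to zero locally uniformly. So $\|\Pi\mathcal V-I\|\le1/2$ for large $\tau$, which gives \eqref{volt}. The bound survives small $L^1$ perturbations of $\varrho$, and hence holds on $\mathcal U$.

Write $p_{\lambda,\theta}=a^\tau(\lambda)\delta_0+q_\lambda\,dr$. Then $\mathcal Vq_\lambda=a^\tau(\lambda)\sigma_r\varrho$, so $\|q_\lambda\|_1\le Ca^\tau(\lambda)$. To commute $r^j$ with $\mathcal V$, use $r^j-r'^j\le\delta r'^j+C_\delta(r-r')^j$ and absorb the term with $\delta$. Subtracting two equations gives a bound for differences. We obtain
\begin{equation}\label{q}
\|\la r\ra^jq_\lambda\|_2\le Ca^\tau(\lambda)\|\la r\ra^j\varrho\|_2,\qquad\|q_\lambda-q'_\lambda\|_2\le Ca^\tau(\lambda)\|\varrho-\varrho'\|_2 .
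\end{equation}
Let $\bar p=\|a^\tau\|_2\delta_0+(\int|q_\lambda|^2d\lambda)^{1/2}dr$. By \eqref{q} with $j=1$, it has bounded mass. By Cauchy--Schwarz in $\lambda$, $|S_\theta|$ is bounded by the convolution of $\bar p$, its reflection, and $|\hat g(\cdot\,\theta)|$. Young's inequality now gives
\[
\|\la r\ra^jS_\theta\|_2\le C\|\la r\ra^{j+1}\hat g(r\theta)\|_2,\qquad\|S_\theta-S'_\theta\|_2\le C\|\la r\ra(\hat g-\hat g')(r\theta)\|_2 .
\]
The same bounds hold for $\int q_\lambda d\lambda$. This function plays the role of $S_\theta$ for $b^\tau$, because the atom of $p$ disappears on integration in $\theta$.

By \eqref{defA}, the Fourier transform of $A^\tau$ at $r\theta$ is a constant times $r^{-2}\theta\otimes\theta\,S_\theta(r)$. Therefore
\[
\|\nabla^{j+1}A^\tau\|_2^2\le C\int_{S^2}\|r^jS_\theta\|_2^2\,d\theta\le C\int\la\xi\ra^{2j+2}|\xi|^{-2}|\hat g|^2d\xi\le C(1+\|g\|_{H^j}^2).
\]
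Differences are treated in the same way. The case $j=3$ bounds $\iint\la r\ra^2|S_\theta|\,dr\,d\theta$. This gives the $W^{2,\infty}$ estimate and, by the Riemann--Lebesgue lemma, the decay at infinity.

Finally, fix $\lambda,\theta,r$. The functions $q^\tau_{\lambda+r/\tau}$ converge to $q^\infty_\lambda$ locally uniformly by Gronwall's lemma, and in $L^1$ by \eqref{q}. Since $a^\tau\to a$ in $L^1\cap L^2$, the bounded functions $S^\tau_\theta(r)$ and $\int q^\tau_\lambda(r)d\lambda$ converge pointwise. The weighted bounds upgrade this to convergence in $L^2(dr\,d\theta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pde}]
For fixed $\tau$, $f^\tau$ solves a linear equation with smooth bounded coefficients $A\ge0$ and $b$. The estimates below are justified by adding a vanishing viscosity to this linear equation. This also shows that $f^\tau\in C([0,T];H^7)$. Consider the maximal interval on which $f^\tau(t)\in\mathcal U$. There the first moment is bounded uniformly in $\tau$, by Lemma \ref{coef}.

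Apply $\partial^\alpha$ with $|\alpha|=8$ to \eqref{BLtau} and test with $\partial^\alpha f^\tau$. The term in which $\partial^\alpha$ does not act on $A$ is nonpositive. If exactly one derivative $\partial_l$ acts on $A$, put $u=\partial^{\alpha-e_l}f^\tau$. By the symmetry of $A$, the term is a multiple of
\[
-\int\partial_lA\,\nabla u\cdot\nabla\partial_lu=\frac12\int\partial_l^2A\,\nabla u\cdot\nabla u .
\]
The other diffusion terms are products of derivatives of $\nabla^2A$ and $\nabla f^\tau$ of total order seven. We treat them by the Gagliardo--Nirenberg--Moser product inequality. The drift is treated likewise, after integrating its top term by parts. With the $L^2$ estimate, this yields
\[
\frac d{dt}\|f^\tau\|_{H^8}\le C\|\mathsf A^\tau\|_{W^{2,\infty}}\|f^\tau\|_{H^8}+C\|\nabla^9\mathsf A^\tau\|_2\|f^\tau\|_{W^{1,\infty}}\le C(1+\|f^\tau\|_{H^8}).
\]
So $f^\tau$ is bounded in $H^8$.

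Let $h=f^\tau-f$ and $(\delta A,\delta b)=\mathsf A^\tau[f^\tau]-\mathsf A^\infty[f]$. Then
\[
\partial_th=\nabla\cdot(A\nabla h-bh)+\nabla\cdot(\delta A\,\nabla f-\delta b\,f).
\]
By Lemma \ref{coef} and the Sobolev inequality,
\[
\|\nabla(\delta A,\delta b)\|_2+\|(\delta A,\delta b)\|_6\le C\|h\|_*+e_\tau(t),
\]
where $\int_0^Te_\tau\,dt\to0$ by dominated convergence. The same bound then holds for $\delta A\nabla f-\delta bf$ in $H^1$. Testing with $h$ controls the growth of $\|h\|_2$. For the frequencies $|\xi|\le1$ in $\|h\|_*$, we use the divergence form and $\|A\nabla h-bh\|_{H^{-1}}\le C\|h\|_2$. Altogether,
\[
\|h(t)\|_*\le C\int_0^t\big(\|h\|_*+e_\tau\big)ds .
\]
Hence $\sup_t\|h\|_*\to0$, and $\sup_t\|h\|_{H^7}\to0$ by interpolation. By \eqref{point}, $f^\tau$ cannot leave $\mathcal U$ before time $T$ when $\tau$ is large. The moment bound gives convergence in $L^1$. This proves Theorem \ref{pde}, and with it Theorem \ref{main}.
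\end{proof}

To justify Remark \ref{exist}, define $\mathcal U$ with $f_0$ in place of $f(t)$. While $f^\tau\in\mathcal U$, its $H^8$ norm, its first moment and $\|\partial_tf^\tau\|_2$ are bounded. By \eqref{point}, it stays in $\mathcal U$ for a time independent of $\tau$. A subsequence converges in $H^7$ and in $\|\cdot\|_*$, uniformly on that interval. By Lemma \ref{coef} the limit solves \eqref{BL}, and it satisfies \eqref{penrose} if $\delta_0$ is small.

\appendix
\section{Functions with spectrum in a thin shell}

We prove Lemma \ref{shell}. Lattice points are counted by comparing with the volume of a $C/L$-neighborhood.

(i) In bipolar coordinates around two points at distance $|q|$, the volume element is $2\pi r_1r_2|q|^{-1}dr_1dr_2$. Two unit shells of width $C\mu^3/L$ with these centers therefore meet in a volume at most $C\mu^6L^{-2}|q|^{-1}$. For $q=2\pi m/L$ this gives at most $C\mu^6L^2/|m|$ lattice points.

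(ii) Let $g=\sum_kg_ke^{ik\cdot y}$, so that $\sum_k|g_k|^2=\|g\|^2/N$. Then
\[
n\int g^4=N\sum_m\Big|\sum_{k-k'=2\pi m/L}g_k\bar g_{k'}\Big|^2 .
\]
For $|m|\le m_0$, bound the inner sum by $\|g\|^2/N$. For $|m|>m_0$, use Cauchy--Schwarz and (i). The total is at most $(Cm_0^3/N+\mu^C/m_0)\|g\|^4$. Take $m_0=N^{1/4}$.

(iii) Fix a Schwartz function $\vartheta\ge0$ with $\vartheta\ge1$ on the unit ball and spectrum in the unit ball. Let $\vartheta_d$ be the periodization of $\vartheta(\cdot/d)$. The function $g\,\vartheta_d(\cdot-x)$ has spectrum in $\{||k|-1|\le\mu^3/L+1/d\}$, which contains at most $\mu^CL^3/d$ lattice points. By Cauchy--Schwarz and Parseval's identity,
\[
\sup_{B(x,d)}g^2\le\mu^C\mathfrak q_x(g),\qquad\mathfrak q_x(g):=\frac1d\int_{\mathbb T}g^2\,\vartheta_d(\cdot-x)^2 .
\]
This is (iii) with $\eta_d=d^{-3}\vartheta_d^2$.

(iv) We have $n\int\mathfrak q_x(g)\,dx\le Cd^2\|g\|^2$. We claim also that $\mathfrak q_x(g)\le\mu^C\|g\|^2$, a discrete form of the Agmon--H\"ormander estimate. The Fourier coefficients of $\vartheta_d$ are $O(d^3/L^3)$ and vanish for $|k|>1/d$. A ball of radius $1/d$ contains at most $C(L/d)^3$ lattice points, of which at most $C\mu^3(L/d)^2$ lie in $\cZ$. Schur's test gives
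\[
\int g^2\,\vartheta_d(\cdot-x)^2\le C\mu^3\frac dL\int g^2,
\]
and the claim follows from $nL\ge1$.

We now use the matrix Chernoff inequality \cite[Theorem 1.1]{Tr}. For independent positive semidefinite matrices $Z_j$ of size $D$, with $\|Z_j\|\le B$ and $\|\sum_j\E Z_j\|\le M$, it states that
\[
\mathbb P\Big(\Big\|\sum_jZ_j\Big\|\ge s\Big)\le D\,(eM/s)^{s/B}\qquad(s\ge eM).
\]
Condition on $|\omega|$, which is at most $2N$ except with probability $e^{-cN}$. Apply the inequality to the forms $\mathfrak q_{x_j}$, with $B=\mu^C$, $M=Cd^2$ and $s=C(M+B\log R)$. A union bound over the radii $d=2^{-i}L\ge1$ gives \eqref{sieve} for these radii. The other radii follow by monotonicity, since $B(x,L)$ covers the torus.\qed

\end{document}
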